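\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,247mm},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\alg}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rc}{\check R}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\End}{End}

\title{The AdS/CFT Yangian, twisted $\alg{gl}(2|2)$\\ and the universal R-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a universal R-matrix for the AdS/CFT worldsheet and the
one-dimensional Hubbard model at finite coupling. Its quasi-triangular Hopf
algebra is a Drinfel'd twist of the ordinary Yangian double of $\alg{gl}(2|2)$,
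with the twist given by a closed recursion. A Poincar\'e--Birkhoff--Witt theorem
for the AdS/CFT Yangian follows. We then classify the finite-dimensional
irreducible representations of this Yangian by a rational function on the
Zhukovsky plane and two polynomials. Up to one-dimensional factors they all arise
by fusion of fundamental magnons, and any two of them in general position have an
R-matrix.
\end{abstract}

\section{Introduction}

The quantum inverse scattering method traces the solvability of a model to a
solution of the Yang--Baxter equation. Drinfel'd explained such solutions as
values of the universal R-matrix of a quasi-triangular Hopf algebra \cite{Dr},
see also \cite{FRT}. For the familiar rational solutions this algebra is a
Yangian double \cite{KT,Naz}, and the finite-dimensional irreducible
representations of the Yangian are labelled by polynomials \cite{Molev}. These
two results say which particles a model can have and how they scatter. Both have
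counterparts for the superalgebras $\alg{gl}(m|n)$ \cite{RS,Zhang}.

One prominent solution has stayed outside this picture. It was found by Shastry
for the Hubbard chain \cite{Shastry}, and it reappeared as the magnon scattering
matrix of the AdS/CFT correspondence \cite{B05,B06}. It depends separately on two
points of an elliptic curve. Its symmetries include centrally extended
$\alg{sl}(2|2)$ with a braided coproduct \cite{GH,PST}, a Yangian \cite{B07} and a
tower of secret generators \cite{MMT}. Beisert and de Leeuw collected these in one
RTT algebra \cite{BdL}, which we call the AdS/CFT Yangian $\Y$.

A universal R-matrix has been sought since these symmetries were discovered.
Beisert and Spill found its classical limit \cite{BS}. Some blocks of the
bound-state scattering matrices were matched with the universal R-matrices of
$\alg{sl}(2)$ and $\alg{gl}(1|1)$ \cite{ADT1}. For the q-deformation of the
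finite-dimensional algebra $\alg{sl}(2)\ltimes\alg{psl}(2|2)\ltimes\C^3$ the
problem was solved in \cite{BdLH}. Beisert, Hecht and Hoare recovered that
solution by contracting $\alg{d}(2,1;\epsilon)\times\alg{sl}(2)$, as a step
towards the full algebra \cite{BHH}. Their programme has since been carried out
for the classical loop and affine bialgebras \cite{BI,BIM}; see \cite{BL} for a
recent account.

The representation theory is also incomplete. The irreducible representations of
the Lie superalgebra are known \cite{MM}, but we know of no classification for
$\Y$. Moreover, some long evaluation representations of the Yangian of \cite{B07}
admit no R-matrix \cite{ADT2}. It has therefore been unclear on which
representations a universal R-matrix should act.

\bigskip

In this paper we address both problems for the undeformed model at finite
coupling. Our first result, Theorem~\ref{thm:twist}, is that
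\begin{equation}
\mathcal R=\mathcal J_{21}\,\mathcal R_{\alg{gl}(2|2)}\,\mathcal J^{-1}
\end{equation}
is a universal R-matrix for AdS/CFT, where $\mathcal J$ is a Drinfel'd twist of
the standard Yangian double of $\alg{gl}(2|2)$. The reason is that, near zero
momentum, the AdS/CFT R-matrix has a single pole, at a fixed difference of
rapidities. It therefore defines an action of the degenerate affine Hecke algebra
\cite{DrH}, and an average over the symmetric group identifies this action with
the standard one. The idea of obtaining Hecke algebras from the poles of an
R-matrix is that of Kang, Kashiwara and Kim \cite{KKK}. Many-particle twists are
known from \cite{MS}. Those factorising twists degenerate at special differences
of rapidities. Ours does not, and this is what allows it to lie in the Yangian
double.

Our second result, Theorem~\ref{thm:class}, classifies the finite-dimensional
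irreducible representations of $\Y$ for arbitrary momenta. It does not follow from
the twist, and its outcome differs from that for $\alg{gl}(2|2)$ \cite{Zhang}: up
to one-dimensional factors, every such representation is a subquotient of a
tensor product of four-dimensional ones. The proof uses an odd reflection, in the
spirit of \cite{odd}.

\bigskip

Section~\ref{sec:setup} fixes the fundamental R-matrix and the algebra $\Y$. The
twist and the universal R-matrix are constructed in section~\ref{sec:twist}.
Section~\ref{sec:reps} contains the classification, and section~\ref{sec:concl}
lists what remains open.

\section{Fundamental R-matrix and its Yangian}
\label{sec:setup}

We work over $\C$, and all tensor products are graded. The coupling $\hbar=i/g$ is
a fixed number with $\hbar^2\neq0,16$.

\subsection{R-matrix}

\paragraph{Representation.}
A magnon is labelled by a point $z$ of the irreducible curve
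\begin{equation}\label{eq:curve}
(\xi-\xi^{-1})(U-U^{-1})=\hbar .
\end{equation}
We put $x^\pm=\xi U^{\pm1}$ and $u^\pm=x^\pm+1/x^\pm=u\pm\hbar/2$. The point of
zero momentum, $\xi=\infty$ and $U=1$, is denoted by $o$. There $w=1/u$ is a local
coordinate.

The space $V=\C^{2|2}$ has even states $\phi^a$ and odd states $\psi^\alpha$,
which are doublets of two copies of $\alg{sl}(2)$. We write $B$ for the projector
onto the $\psi^\alpha$ and $\Pi$ for the graded permutation. With
$\varepsilon^{12}=\varepsilon_{12}=1$, the supercharges act on $V(z)$ by
\begin{equation}\label{eq:susy}
\begin{aligned}
Q^\alpha_a\phi^b&=\delta_a^b\psi^\alpha,&
Q^\alpha_a\psi^\beta&=(U^2-1)\,\varepsilon^{\alpha\beta}\varepsilon_{ab}\phi^b,\\
S^a_\alpha\phi^b&=\varepsilon^{ab}\varepsilon_{\alpha\beta}\psi^\beta/x^+,\qquad&
S^a_\alpha\psi^\beta&=(x^+-x^-)\,\delta_\alpha^\beta\phi^a .
\end{aligned}
\end{equation}
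Their coproducts are $\Delta Q=Q\otimes1+U\otimes Q$ and
$\Delta S=S\otimes1+U^{-1}\otimes S$.

\paragraph{Matrix elements.}
For two points $z_1,z_2$ and signs $\epsilon,\epsilon'$ we abbreviate
\[
\delta=u_1-u_2,\qquad d_j=x_j^+-x_j^-,\qquad N=x_2^+-x_1^-,\qquad
m^{\epsilon\epsilon'}=1-1/(x_1^\epsilon x_2^{\epsilon'}).
\]
These quantities obey
\begin{equation}\label{eq:ids}
\begin{gathered}
(x_1^\pm-x_2^\pm)\,m^{\pm\pm}=\delta,\qquad
(x_1^+-x_2^-)\,m^{+-}=\hbar+\delta,\qquad
N m^{-+}=\hbar-\delta,\\
m^{+-}m^{-+}-m^{++}m^{--}=d_1d_2/(x_1^+x_1^-x_2^+x_2^-).
\end{gathered}
\end{equation}
Let $\Phi=\phi^1\phi^2-\phi^2\phi^1$ and $\Psi=\psi^1\psi^2-\psi^2\psi^1$. The
intertwiner $\Rc(z_1,z_2):V(z_1)\otimes V(z_2)\to V(z_2)\otimes V(z_1)$ of
\cite{B05,B06} reads
\begin{equation}\label{eq:R1}
\begin{aligned}
\Rc\,\phi^{(a}\phi^{b)}&=\phi^{(a}\phi^{b)},&
N\Rc\,\psi^\alpha\phi^a&=d_1\,\psi^\alpha\phi^a+U_2(x_2^--x_1^-)\,\phi^a\psi^\alpha,\\
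\Rc\,\psi^{(\alpha}\psi^{\beta)}&=D\,\psi^{(\alpha}\psi^{\beta)},\quad&
U_1N\Rc\,\phi^a\psi^\alpha&=(x_2^+-x_1^+)\,\psi^\alpha\phi^a+U_2d_2\,\phi^a\psi^\alpha,
\end{aligned}
\end{equation}
together with $\Rc\Phi=A\Phi+C\Psi$ and $\Rc\Psi=E\Psi+C'\Phi$. Here
$C'=-U_1U_2d_1d_2C$ and
\begin{equation}\label{eq:R2}
\begin{aligned}
D&=\frac{U_2}{U_1}\,\frac{x_1^+-x_2^-}{N},&
A&=1+2\,\frac{x_1^--x_2^-}{N}\,\frac{m^{+-}}{m^{++}},\\
C&=\frac{2U_2(x_1^--x_2^-)}{Nx_1^+x_2^+m^{++}},\qquad&
E&=D-2\,\frac{U_2}{U_1}\,\frac{x_1^+-x_2^+}{N}\,\frac{m^{-+}}{m^{--}}.
\end{aligned}
\end{equation}
We take from \cite{B05,B06} that $\Rc$ satisfies the Yang--Baxter equation in
braid form and
\begin{equation}\label{eq:unit}
\Rc(z_2,z_1)\Rc(z_1,z_2)=1,\qquad \Rc(z,z)=1 .
\end{equation}
Its equivalence with Shastry's matrix is shown in \cite{B06}. We set $R=\Pi\Rc$.
The above expressions give
\begin{equation}\label{eq:Ro}
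R(o,z)=U(z)^{B}\otimes1,\qquad R(z,o)=1\otimes U(z)^{-B}.
\end{equation}

\paragraph{Small momenta.}
The following property will determine the twist.

\begin{lemma}\label{lem:sigma}
There is a matrix $\Sigma(z_1,z_2)$, holomorphic at $(o,o)$, such that
\begin{equation}\label{eq:sigma}
\Rc=\frac{\hbar-\delta\,\Sigma}{\hbar-\delta}.
\end{equation}
It agrees with $\Rc$ on the axes $w_1w_2=0$.
\end{lemma}

\begin{proof}
The functions $m^{\epsilon\epsilon'}$, $U_j$ and $d_j$ are holomorphic and non-zero
at $(o,o)$. By \eqref{eq:ids} we have $(\hbar-\delta)\Rc=X+\delta X'$ with $X,X'$
holomorphic. On the diagonal $X=\hbar$ by \eqref{eq:unit}. Hence
$(X-\hbar)/\delta=w_1w_2(X-\hbar)/(w_2-w_1)$ is holomorphic, and we can take
$\Sigma=-X'-(X-\hbar)/\delta$. On the axes $\delta=\infty$, which gives the last
claim.
\end{proof}

Replacing $\Sigma$ by $\Pi$ in \eqref{eq:sigma} gives the standard
$\alg{gl}(2|2)$ solution, which we denote by $\Rc_0=\Pi R_0$.

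\subsection{Yangian}

The algebra $\Y$ of \cite{BdL} is generated by an invertible central element $\UU$
and the entries of an even $\End(V)$-valued series
\[
T(z)=\UU^B+\sum_{r\geq1}T^{(r)}w^r .
\]
Its relations are
\begin{equation}\label{eq:rtt}
\Rc(z_1,z_2)\,T_1(z_1)T_2(z_2)=T_1(z_2)T_2(z_1)\,\Rc(z_1,z_2),
\end{equation}
read as power series after multiplication by $w_1w_2(\hbar-\delta)$. The coproduct
is $\Delta T=T_{[2]}T_{[1]}$, where the brackets label the copies of $\Y$. For each
point $z'$ of the affine curve \eqref{eq:curve}, the map $T(z)\mapsto R(z,z')$ is a
representation on $V(z')$, and $\Rc$ intertwines the tensor products of these
representations.

With $\Rc_0$ in place of $\Rc$ and $\UU=1$ we obtain the standard Yangian $\Y_0$ of
$\alg{gl}(2|2)$. If $\UU$ is kept, the substitution $T\to\UU^{-B}T$ shows that the
algebra is $\Y_0[\UU^{\pm1}]$.

\section{Universal R-matrix as a twist}
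\label{sec:twist}

We first relate $\Rc$ to $\Rc_0$ on any number of particles. We then assemble
these transformations into one element of the tensor square of the Yangian double.

\subsection{Many-particle twist}

Let $\mathcal M_n$ be the space of germs at $(o,\ldots,o)$ of holomorphic
$V^{\otimes n}$-valued functions. Let $K_i$ exchange the arguments $z_i$ and
$z_{i+1}$, and put $\delta_i=u_i-u_{i+1}$. By the Yang--Baxter equation and
\eqref{eq:unit}, the operators
\[
r_i=\Rc_{i,i+1}(z_{i+1},z_i)\,K_i
\]
generate an action of $S_n$ on meromorphic germs. We define $r_i^0$ from $\Rc_0$ in
the same way.

\paragraph{Hecke algebra.}
By Lemma~\ref{lem:sigma},
\begin{equation}\label{eq:hecke}
\sigma_i:=\Bigl(1+\frac\hbar{\delta_i}\Bigr)r_i-\frac\hbar{\delta_i}
=\Sigma_{i,i+1}(z_{i+1},z_i)\,K_i+\hbar\,w_iw_{i+1}\,\frac{K_i-1}{w_{i+1}-w_i}.
\end{equation}
Thus $\sigma_i$ preserves $\mathcal M_n$.

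The $\sigma_i$ again satisfy the relations of $S_n$. Indeed, the scalar operators
$(1+\hbar/\delta_i)K_i-\hbar/\delta_i$ do so, since they form the polynomial
representation of the degenerate affine Hecke algebra \cite{DrH}. Permutations are
linearly independent over the rational functions. The relations therefore hold in
$\C(u_1,\ldots,u_n)\rtimes S_n$, where $K_i$ may be replaced by $r_i$. We write
$\sigma_\pi$ for the operator of $\pi\in S_n$.

For a scalar germ $\gamma$ we have
\begin{equation}\label{eq:cross}
\sigma_i\,\gamma=(K_i\gamma)\,\sigma_i+\hbar\,(K_i\gamma-\gamma)/\delta_i .
\end{equation}
The operators $\sigma_i^0$ built from $\Rc_0$ obey the same rule. On constant
vectors they act as $\Pi_{i,i+1}$.

\paragraph{Recursion.}
A superscript $\hat S$ will mean that an operator acts on the particles outside
the set $S$, with their arguments, and as the identity on those in $S$.

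\begin{lemma}\label{lem:F}
There are even matrices $F_n(z_1,\ldots,z_n)$ on $V^{\otimes n}$, with $F_0=F_1=1$,
which are rational on the curve, holomorphic at $(o,\ldots,o)$, and satisfy
\begin{align}
r_iF_n&=F_nr_i^0,\label{eq:Fint}\\
F_n\big|_{z_j=o}&=(U_1\cdots U_{j-1})^{B_j}\,F_{n-1}^{\hat\jmath}.\label{eq:Fvac}
\end{align}
In particular $F_n(o,\ldots,o)=1$, so $F_n$ has a holomorphic inverse there.
\end{lemma}

\begin{proof}
Suppose that $F_k$ is known for $k<n$. For non-empty $S\subset\{1,\ldots,n\}$ put
\[
G^S=\prod_{j\in S}\Bigl(\prod_{i<j,\ i\notin S}U_i\Bigr)^{B_j}F_{n-|S|}^{\hat S},
\qquad
G=\sum_{S\neq\emptyset}(-1)^{|S|+1}G^S .
\]
At $z_j=o$ the terms $S\not\ni j$ and $S\cup\{j\}$ cancel by the induction
hypothesis. Only $G^{\{j\}}$ survives, so $G$ satisfies \eqref{eq:Fvac}.

We claim that $\sigma_iG-G\sigma_i^0$ maps $\mathcal M_n$ into
$w_1\cdots w_n\mathcal M_n$. It suffices to restrict the result to each hyperplane
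$z_j=o$. If $j\neq i,i+1$, the prefactor in \eqref{eq:Fvac} is symmetric in
$z_i,z_{i+1}$ and acts only on particle $j$. The claim then follows from
\eqref{eq:Fint} for $n-1$ particles. If $j=i$ or $j=i+1$, the second term in
\eqref{eq:hecke} drops out. By \eqref{eq:Ro} the first term moves the particle at
$o$ past its neighbour $z$ and supplies a factor $U(z)^{\mp B}$. This is exactly
the change of the prefactor in \eqref{eq:Fvac}.

Now define $F_n$ by its values on constant vectors $v\in V^{\otimes n}$,
\begin{equation}\label{eq:Fdef}
F_n\,v=\frac1{n!}\sum_{\pi\in S_n}\sigma_\pi\bigl(G\,\Pi_\pi^{-1}v\bigr).
\end{equation}
Then $\sigma_iF_nv=F_n\Pi_{i,i+1}v=F_n\sigma_i^0v$. By \eqref{eq:cross} this
identity extends from constant vectors to $\mathcal M_n$, and \eqref{eq:Fint}
follows. The $\sigma_i$ commute with multiplication by $w_1\cdots w_n$. By the
claim, every term in \eqref{eq:Fdef} thus equals $Gv$ modulo $w_1\cdots w_n$. This
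proves \eqref{eq:Fvac}. All steps preserve rationality.
\end{proof}

For two particles $G=U_1^{B_2}$, and the recursion gives
\begin{equation}\label{eq:F2}
F_2=\frac12\Bigl[U_1^{B_2}+\Sigma(z_2,z_1)\,U_2^{B_2}\,\Pi
+\frac\hbar\delta\bigl(U_2^{B_2}-U_1^{B_2}\bigr)\Pi\Bigr].
\end{equation}

\subsection{Universal R-matrix}

\paragraph{Yangian double.}
We recall the standard double construction \cite{Dr,KT,Naz} in the form that we
need. Let $\Y_0^*$ be the space of all linear forms on $\Y_0$, which is the
completed algebra of negative modes. By the defining relations of $\Y_0$, a form
$X$ is the same as a sequence
\[
X_n=X\bigl(T_1(z_1)\cdots T_n(z_n)\bigr)\in\End(V^{\otimes n})[[w_1,\ldots,w_n]],
\qquad n\geq0,
\]
subject to
\begin{equation}\label{eq:dual}
[X_n,r_i^0]=0,\qquad X_n\big|_{z_j=o}=X_{n-1}^{\hat\jmath}.
\end{equation}
Sequences are multiplied termwise. In the same way, the completed tensor square
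$(\Y_0\otimes\Y_0)^*$ consists of double sequences $X_{m,n}$ which obey
\eqref{eq:dual} in each of the two groups of particles. The coproduct is
$(\Delta X)_{m,n}=X_{m+n}$.

The double $\mathcal D$ is generated by $\Y_0$ and $\Y_0^*$. Its universal R-matrix
$\mathcal R_0$ is the canonical element of $\Y_0^*\,\hat\otimes\,\Y_0$, where the
completion refers to the order in $w$. It has an evaluation representation
\[
\pi_z(X)=X_1(z),\qquad \pi_z\bigl(T(z')\bigr)=R_0(z',z),
\]
and $(\pi_{z_1}\otimes\pi_{z_2})\mathcal R_0=R_0(z_1,z_2)$. R-matrices are expanded
here in their first argument.

Among the primitive generators $T^{(1)}$ of $\Y_0$ there is a combination which
acts as $B$ on $V$. We call it $B$ as well. The sequence $U_1\cdots U_n$ defines a
central group-like element $\mathcal U\in\Y_0^*$. We write
$\mathcal U^{B}=\exp(\log\mathcal U\otimes B)$.

\paragraph{Twist.}
We can now state the first main result.

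\begin{theorem}\label{thm:twist}
There is an element $\mathcal J\in\mathcal U^{B}\cdot(\Y_0\otimes\Y_0)^*$ which acts
on $m+n$ evaluation representations as
\begin{equation}\label{eq:J}
\mathcal J_{m,n}=(F_m\otimes F_n)^{-1}F_{m+n}.
\end{equation}
It is a Drinfel'd twist. Hence $\mathcal D$, with coproduct
$\mathcal J\Delta(\cdot)\mathcal J^{-1}$, is a quasi-triangular topological Hopf
superalgebra with universal R-matrix
$\mathcal R=\mathcal J_{21}\mathcal R_0\mathcal J^{-1}$. Moreover:
\begin{enumerate}
\item[(a)] $(\pi_{z_1}\otimes\pi_{z_2})\mathcal R$ is the AdS/CFT R-matrix
$R(z_1,z_2)$.
\item[(b)] The map $T(z)\mapsto(\pi_z\otimes\mathrm{id})\mathcal R$,
$\UU\mapsto\mathcal U$ is a homomorphism from $\Y$ to the twisted double, and it
respects the coproducts.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:Fint}, $\mathcal J_{m,n}$ commutes with $r_i^0$ for $i\neq m$. By
\eqref{eq:Fvac},
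\[
\mathcal J_{m,n}\big|_{z_j=o}=
\begin{cases}
\mathcal J_{m-1,n}^{\hat\jmath},&j\leq m,\\
(U_1\cdots U_m)^{B_j}\,\mathcal J_{m,n-1}^{\hat\jmath},&j>m.
\end{cases}
\]
The matrix $(U_1\cdots U_m)^{B_{m+1}+\ldots+B_{m+n}}$, by which $\mathcal U^B$ acts,
has the same two properties. Therefore $\mathcal U^{-B}\mathcal J_{m,n}$ satisfies
\eqref{eq:dual} in both groups, and so does its inverse. This shows that
$\mathcal J$ exists and is invertible. It is normalised because
$\mathcal J_{0,n}=\mathcal J_{m,0}=1$.

It remains to prove the cocycle identity
\[
\mathcal J_{12}\,(\Delta\otimes\mathrm{id})\mathcal J
=\mathcal J_{23}\,(\mathrm{id}\otimes\Delta)\mathcal J .
\]
Conjugation by $\mathcal U^B$ preserves the conditions \eqref{eq:dual}. Both sides
therefore equal $\mathcal U_1^{B_2+B_3}\mathcal U_2^{B_3}$ times an element of
$(\Y_0^{\otimes3})^*$, and they are determined by their action on $l+m+n$
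particles. There both are $(F_l\otimes F_m\otimes F_n)^{-1}F_{l+m+n}$.

Since $\mathcal J_{1,1}=F_2$, statement (a) is \eqref{eq:Fint} for two particles.
In (b), the relations \eqref{eq:rtt} follow from (a) and the Yang--Baxter equation
for $\mathcal R$. The coproduct follows from
$(\mathrm{id}\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}$ for the
twisted $\Delta$. Finally, $\pi_o\otimes\mathrm{id}$ sends $\mathcal J$ and
$\mathcal R_0$ to $1$ and $\mathcal J_{21}$ to $\mathcal U^B$. The constant term of
$T(z)$ thus has the required image.
\end{proof}

\paragraph{Dressing factor.}
Let $\varsigma(z_1,z_2)$ be a scalar, holomorphic at $(o,o)$, with
$\varsigma(z_1,z_2)\varsigma(z_2,z_1)=1$ and $\varsigma(o,z)=1$. Then
$\varsigma\Rc$ satisfies \eqref{eq:unit}, \eqref{eq:Ro} and Lemma~\ref{lem:sigma}.
Apart from rationality nothing else was used, so Theorem~\ref{thm:twist} holds for
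$\varsigma R$ as well. The dressing factor of \cite{BES} is of this form, by the
integral representation of \cite{DHM}.

\subsection{Consequences for the Yangian}

\paragraph{Basis.}
The matrices $F_n$ also determine the size of $\Y$.

\begin{corollary}\label{cor:pbw}
For any ordering of the generators $T^{(r)}_{kl}$, the ordered monomials in which
no odd generator is repeated form a basis of $\Y$ over $\C[\UU^{\pm1}]$.
\end{corollary}

\begin{proof}
Consider the free algebra on these generators over $\C[\UU^{\pm1}]$, with
$\deg T^{(r)}=r$. Put $\bT=T_1(z_1)\cdots T_n(z_n)$ and define a linear map by
\[
\Theta(\bT)=F_n^{-1}\,\bT\,F_n .
\]
At $z_j=o$ this formula reduces to the one for $n-1$ by \eqref{eq:Fvac}, so
$\Theta$ is well defined. It is the identity up to terms of lower degree, and hence
bijective. Let a prime denote the exchange of $z_i$ and $z_{i+1}$. By
\eqref{eq:Fint},
\[
\Theta\bigl(\Rc_{0}\bT-\bT'\Rc_{0}\bigr)
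=(F_n')^{-1}\bigl(\Rc\,\bT-\bT'\Rc\bigr)F_n ,
\]
where the R-matrices act on particles $i,i+1$. Thus $\Theta$ maps the ideal of
relations of $\Y_0[\UU^{\pm1}]$ onto that of $\Y$, and the two ideals have the same
leading terms. The associated graded algebra of $\Y_0$ is free supercommutative
\cite{Gow}. The same is therefore true of $\Y$ over $\C[\UU^{\pm1}]$.
\end{proof}

\paragraph{Transfer matrices.}
Fix the differences of the $u_j$, and let $\mathcal N\subset V^{\otimes n}$ be a
subspace preserved by $\bT$ for $\Y_0[\UU^{\pm1}]$, as in the usual fusion
procedure. Then $\Theta$ maps the supertrace of $\bT$ over $\mathcal N$ to the
supertrace over $F_n\mathcal N$ in $\Y$. For two such subspaces $\mathcal J$
preserves $\mathcal N\otimes\mathcal N'$, so that
$F_{m+n}(\mathcal N\otimes\mathcal N')=F_m\mathcal N\otimes F_n\mathcal N'$. Hence
$\Theta$ is multiplicative on fused transfer matrices. Every polynomial relation
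among those of $\alg{gl}(2|2)$, such as the Hirota equation, is therefore also an
identity in $\Y$. Such relations were studied for eigenvalues in \cite{B06}.

\section{Finite-dimensional representations}
\label{sec:reps}

From now on we number the basis of $V$ as
$(e_1,e_2,e_3,e_4)=(\psi^1,\phi^1,\phi^2,\psi^2)$. The weights under the Cartan
generators $(h_\psi,h_\phi)$ are $(1,0)$, $(0,1)$, $(0,-1)$ and $(-1,0)$. The
entry $T_{kl}$ has the weight of $e_l$ minus that of $e_k$.

This grading is inner \cite{BdL}. To first order in $w_1$ one has
$1+A=-2\hbar w_1$ and $D+E=-2\hbar U_2w_1$. The same order of \eqref{eq:rtt} then
shows that multiples of $T^{(1)}_{22}-T^{(1)}_{33}$ and
$\UU^{-1}(T^{(1)}_{11}-T^{(1)}_{44})$ act as $h_\phi$ and $h_\psi$. Every
finite-dimensional irreducible module is thus a sum of weight spaces.

\begin{theorem}\label{thm:class}
A finite-dimensional irreducible $\Y$-module $M$ is generated by a vector $v$ with
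$T_{kl}(z)v=0$ for $k>l$ and $T_{kk}(z)v=\lambda_k(z)v$. The series $\lambda_k$
determine $M$ up to parity. Four series with $\lambda_2(o)=1$ occur in this way if
and only if
\begin{equation}\label{eq:hw}
\frac{\lambda_1}{\lambda_2}=f(x^+),\qquad
\frac{\lambda_2}{\lambda_3}=\frac{P(u^-)}{P(u^+)},\qquad
\frac{\lambda_3}{\lambda_4}=f(1/x^-),
\end{equation}
where $f$ is a rational function, in lowest terms
\[
f(y)=f(\infty)\prod_{j=1}^m\frac{y-b_j}{y-a_j},\qquad f(0)f(\infty)=1,
\]
and $P,\tilde P$ are monic polynomials such that
\begin{equation}\label{eq:PP}
\frac{P(u^+)\tilde P(u^+)}{P(u^-)\tilde P(u^-)}
=\prod_{j=1}^m\frac{u^--b_j-1/b_j}{u^+-a_j-1/a_j}.
\end{equation}
If $\dim M>1$, then up to parity and a scalar factor in $T(z)$ the module $M$ is a
subquotient of some $V(z_1)\otimes\ldots\otimes V(z_n)$.
\end{theorem}

The proof occupies the next three subsections.

\subsection{Highest weights}

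\paragraph{Compression.}
Let $\nu$ be a real linear function of the weights, and let $M$ be a
finite-dimensional weight-graded space. Denote by $M_\nu$ the subspace on which
$\nu$ is maximal. The \emph{compression} of an operator is its block from $M_\nu$
to $M_\nu$. We order the states of $V^{\otimes n}$ lexicographically by the values
of $\nu$ on the $n$ factors.

\begin{lemma}\label{lem:gauss}
Let $R$ be any meromorphic weight-preserving matrix with $R(o,z)$ diagonal and
invertible. Let $T(z)$ be a weight-preserving solution of
$R_{12}T_1T_2=T_2T_1R_{12}$ on $M$, with compression $t(z)$. Define
$\bR_{1\ldots n}=\bR_{2\ldots n}R_{1n}\cdots R_{12}$. Then
$\bR=\bR_+\bar\bR\,\bR_-$ with $\bR_+$ unipotent raising, $\bR_-$ unipotent
lowering and $\bar\bR$ block diagonal. The compression of $T_1\cdots T_n$ equals
\begin{equation}\label{eq:comp}
\bR_-^{-1}\,t_1\cdots t_n\,\bR_- .
\end{equation}
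For $n=2$ we also have $\bar R_{12}t_1t_2=t_2t_1\bar R_{12}$.
\end{lemma}

\begin{proof}
Setting $z_1=o$, then $z_2=o$, and so on, makes $\bR$ diagonal and invertible. Its
principal minors are therefore non-zero, and the decomposition exists.

Let $X$ and $X'$ be the compressions of $T_1\cdots T_n$ and $T_n\cdots T_1$, so
that $\bR X=X'\bR$. In $X$ the factor $T_1$ acts last and must end in $M_\nu$. It
thus cannot raise the first factor of $V^{\otimes n}$. If it leaves $\nu$ unchanged
there, the same reasoning applies to $T_2$, and so forth. Hence $X$ is lowering with
diagonal part $t_1\cdots t_n$. Similarly $X'$ is raising with diagonal part
$t_n\cdots t_1$. In
\[
\bar\bR\,(\bR_-X\bR_-^{-1})=(\bR_+^{-1}X'\bR_+)\,\bar\bR
\]
the left side is lowering and the right side is raising. Both therefore equal their
diagonal parts.
\end{proof}

We draw two conclusions from \eqref{eq:comp}. If $M$ is irreducible, then $M_\nu$ is
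irreducible under $t$. If $M_\nu$ is a line $\C v$, then $t$ determines all matrix
elements from $v$ to $v$, and hence the irreducible subquotient containing $v$.
Note that the lemma applies again to the pair $\bar R,t$.

Now let $M$ be a finite-dimensional irreducible $\Y$-module. For generic $\nu$ the
matrices $t$ and $\bar R$ are diagonal. The entries of $t$ then commute, so $M_\nu$
is a line. For the order $e_1>e_2>e_3>e_4$ this gives the vector $v$ and the series
$\lambda_k$ of the theorem. For the order $e_2>e_1>e_4>e_3$ it gives a vector
$\tilde v$ with $T_{kk}\tilde v=\mu_k\tilde v$. By Corollary~\ref{cor:pbw}, each of
the two vectors generates $M$ under its own lowering operators. Consequently
\[
v\in M_{h_\psi},\qquad \tilde v\in M_{h_\phi},\qquad v,\tilde v\in M_{h_\psi+h_\phi}.
\]

\paragraph{Even roots.}
Take $\nu=h_\psi$. On the states $\phi^a\phi^b$ the matrix $\bar R$ is the Schur
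complement of $R$ with respect to $\psi^2\psi^1$. It equals $1$ on the triplet. On
the singlet, \eqref{eq:R2} and \eqref{eq:ids} give
\[
-A+\frac{CC'}{E-D}
=-1-\frac{2(x_1^--x_2^-)\,m^{--}}{N\,m^{-+}}
=\frac{\delta+\hbar}{\delta-\hbar}.
\]
For $\nu=h_\phi$ and the states $\psi^\alpha\psi^\beta$ we find $-D$ on the
triplet, and on the singlet
\[
E+\frac{CC'}{1-A}
=D-2\,\frac{U_2}{U_1}\,\frac{(x_1^+-x_2^+)\,m^{++}}{N\,m^{+-}}
=-D\,\frac{\delta-\hbar}{\delta+\hbar}.
\]
These are the rational $\alg{gl}(2)$ R-matrices with parameters $\pm\hbar$, familiar
from the nested Bethe ansatz \cite{MR}. The corresponding $2\times2$ blocks of $t$
thus represent the Yangian of $\alg{gl}(2)$.

For the R-matrix $\delta-\hbar\Pi$ of $\alg{gl}(2)$, a highest vector killed by
$t_{12}$ in a finite-dimensional module has $t_{11}/t_{22}=P(u^+)/P(u^-)$ for a monic
polynomial $P$ \cite[Theorem 3.3.3]{Molev}. Here $v$ is killed by $T_{32}$ and
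$\tilde v$ by $T_{41}$. We obtain monic polynomials $P,\tilde P$ with
\begin{equation}\label{eq:even}
\frac{\lambda_2}{\lambda_3}=\frac{P(u^-)}{P(u^+)},\qquad
\frac{\mu_1}{\mu_4}=\frac{\tilde P(u^+)}{\tilde P(u^-)}.
\end{equation}

\paragraph{Odd root.}
Take the order $e_1>e_2>e_3>e_4$ and $n=2$. The row of $R_-$ for the lowest state of
a weight space is the row of $R$ divided by its diagonal entry. We need the entries
\[
\rho=\frac{R_{21,12}}{R_{21,21}}=\frac{U_1d_1}{x_2^+-x_1^+},\qquad
\rho'=\frac{R_{41,32}}{R_{41,41}}=\frac{C}{E-D}=\frac{-1}{U_1(x_1^-x_2^+-1)}.
\]
Each connects two adjacent states of a weight space. By \eqref{eq:comp}, the matrix
elements from $v$ to $v$ are
\begin{align*}
\langle T_{21}(z_1)T_{12}(z_2)\rangle
&=\pm\rho\,\bigl(\lambda_2(z_1)\lambda_1(z_2)-\lambda_1(z_1)\lambda_2(z_2)\bigr),\\
\langle T_{43}(z_1)T_{12}(z_2)\rangle
&=\pm\rho'\bigl(\lambda_4(z_1)\lambda_1(z_2)-\lambda_3(z_1)\lambda_2(z_2)\bigr).
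\end{align*}
Since $\dim M<\infty$, both kernels have finite rank, i.e.\ they are finite sums of
products of a series in $w_1$ and a series in $w_2$. Write $\lambda_1/\lambda_2=f(x^+)$
as a series in $1/x^+$, and put $\tilde f=\lambda_3/\lambda_4$. After removing factors
which depend on one point only, we see that
\[
\frac{f(x_1^+)-f(x_2^+)}{x_1^+-x_2^+}
\qquad\text{and}\qquad
\frac{f(x_2^+)-\tilde f(z_1)}{x_2^+-1/x_1^-}
\]
have finite rank.

The coefficients of the first kernel form the Hankel matrix of $f$, so $f$ is
rational by Kronecker's criterion. The second kernel therefore also has finite rank
with $f(1/x_1^-)$ in place of $\tilde f(z_1)$. But $1/(x_2^+-1/x_1^-)$ has infinite
rank, so $\tilde f=f(1/x^-)$. At $z=o$ we find $f(\infty)=\UU$ and $f(0)=\UU^{-1}$.
This proves \eqref{eq:hw}.

\subsection{Odd reflection}

To obtain \eqref{eq:PP} we must express $\mu$ in terms of $\lambda$. In this
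subsection $\nu=h_\psi+h_\phi$. The compression $t$ then has two blocks, on
$\langle e_1,e_2\rangle$ and $\langle e_3,e_4\rangle$, and it obeys
\begin{equation}\label{eq:levi}
\bar R_{12}\,t_1t_2=t_2t_1\,\bar R_{12}.
\end{equation}
Solutions of \eqref{eq:levi} can be tensored, and each block can be multiplied by its
own scalar series. We will build $M_\nu$ from two-dimensional solutions.

\paragraph{Two-state multiplets.}
The supercharges $q=Q^1_1$, $q'=S^2_2$, $s=S^1_1$ and $s'=Q^2_2$ preserve $\nu$. Let
$p=(x^+,x^-,U)$ be any triple of non-zero numbers with $x^+=U^2x^-$, not necessarily on
the curve. Let $W(p)$ be spanned by $\phi,\psi$, with the non-zero actions
\[
q\phi=\psi,\qquad q'\phi=\psi/x^+,\qquad s\psi=(x^+-x^-)\phi,\qquad s'\psi=(U^2-1)\phi .
\]
By \eqref{eq:susy}, $\langle e_1,e_2\rangle$ is $W(z)$. Likewise
$\langle e_3,e_4\rangle$ is $W(z^\sharp)$ with reversed parity, where
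$z^\sharp=(1/x^-,1/x^+,U)$ and $e_4$ plays the role of $\phi$.

For generic $p_1,p_2$, the space $W(p_1)\otimes W(p_2)$ is freely generated from
$\phi\phi$ by the anticommuting operators $q,q'$. The operators $s,s'$ kill
$\phi\phi$, and their anticommutators with $q,q'$ are scalars symmetric in $p_1,p_2$.
There is thus a unique intertwiner $\Rc(p_1,p_2)$ fixing $\phi\phi$. Evaluating it on
$q\phi\phi$, $q'\phi\phi$ and $qq'\phi\phi$ gives the formulae \eqref{eq:R1}. We put
\[
t^p(z)=R(z,p)\oplus R(z^\sharp,p)\qquad\text{on }V\otimes W(p).
\]

\begin{lemma}\label{lem:off}
For all parameters, $t^p$ solves \eqref{eq:levi} and $\Rc(p_1,p_2)$ solves the
Yang--Baxter equation.
\end{lemma}

\begin{proof}
If $x_1^-=x_2^+$, then $q'\phi\phi=q\phi\phi/x_1^+$ in $W(p_1)\otimes W(p_2)$. The
state $\phi\phi$ then generates a copy of $W(x_1^+,x_2^-,U_1U_2)$. Suppose that $p$
has $u^+-u^-=n\hbar$ for an integer $n\geq1$. By iteration, $W(p)$ is the submodule
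generated by $\phi^{\otimes n}$ in a product $W(z_1)\otimes\ldots\otimes W(z_n)$ with
all $z_k$ on the curve. This product is the space $M'_\nu$ of the $\Y$-module
$M'=V(z_1)\otimes\ldots\otimes V(z_n)$, so it carries a solution $t$ of
\eqref{eq:levi}.

Each block of $t$ intertwines the coproduct of the four supercharges with its
opposite, and it rescales $\phi\otimes\phi^{\otimes n}$. By the generation and
uniqueness statements above, $t$ preserves $W(p)$ and agrees there with $t^p$ up to a
scalar in each block. In the same way, products of fundamental R-matrices restrict to
$\Rc(p_1,p_2)$. Both claims thus hold for such parameters. They are rational
identities, and these parameters are Zariski dense.
\end{proof}

\paragraph{Domain walls.}
Take $p_j=(a_j,b_j,U_j)$ and the solution $t$ on $W(p_1)\otimes\ldots\otimes W(p_m)$.

\begin{lemma}\label{lem:dw}
If $a_i\neq b_j$ for all $i,j$, then $\psi^{\otimes m}$ and $\phi^{\otimes m}$ belong
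to the same irreducible subquotient.
\end{lemma}

\begin{proof}
Let $Z$ be the matrix element of $t_{12}(z_1)\cdots t_{12}(z_m)$ from
$\psi^{\otimes m}$ to $\phi^{\otimes m}$. It is a free-fermion domain wall partition
function, and these are known to factorise \cite{CFWZ}. We recall the argument,
allowing the $z_i$ to leave the curve.

Up to sign, $Z$ is the diagonal entry at $\phi^{\otimes m}\psi^{\otimes m}$ of the
product of $m^2$ matrices $\Rc(z_i,p_j)$ which exchanges the two groups. Multiply each
matrix by its factor $U_1N$. By \eqref{eq:R1}, an entry then contains $U_1$ exactly when
the second incoming state is $\phi$, and $U_2$ exactly when the second outgoing state is
$\psi$. By charge conservation, all configurations carry the same monomial in the $U$'s.
What remains is a homogeneous polynomial of degree $m^2$ in the $x_i^\pm,a_j,b_j$.

By the Yang--Baxter equation, exchanging two neighbours within a group multiplies $Z$ by
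$D^{\pm1}$. The polynomial is therefore divisible by one factor of the form $a_i-b_j$ for
each pair of the $p$'s, and by one of the form $x_i^+-x_j^-$ for each pair of the $z$'s.
Each $W(p_j)$ must turn from $\psi$ to $\phi$, which gives further factors $a_j-b_j$.
These $m^2$ factors exhaust the degree.

The remaining constant is non-zero. Indeed, for $z_i=p_i$ the exchange of the two groups
is a product of transpositions of equal parameters, so it acts as the identity by
\eqref{eq:unit}. Hence $Z\neq0$ for generic $z_i$ on the curve. The same argument applies
to $t_{21}(z_1)\cdots t_{21}(z_m)$ from $\phi^{\otimes m}$ to $\psi^{\otimes m}$, with
$x_i^+-x_i^-$ in place of $a_j-b_j$.
\end{proof}

\paragraph{Reflected weight.}
By \eqref{eq:R1}, the diagonal entries of $R(z,p_j)$ are, up to a common factor,
\begin{equation}\label{eq:diag}
\psi\psi:\ U_j(b_j-x^+),\quad
\phi\psi:\ a_j-x^+,\quad
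\psi\phi:\ UU_j(b_j-x^-),\quad
\phi\phi:\ U(a_j-x^-).
\end{equation}
Those of the second block follow from $x^\pm\to1/x^\mp$.

Return to the module $M$ and its function $f$. If $f=\pm1$, then
$\operatorname{diag}(\lambda_k)$ is a one-dimensional solution of \eqref{eq:levi}, so
$M_\nu=\C v$ and $\mu=\lambda$. Otherwise $f(0)f(\infty)=1$ allows us to write
\[
f(y)=\prod_{j=1}^mU_j\,\frac{y-b_j}{y-a_j},\qquad U_j^2=a_j/b_j .
\]
By \eqref{eq:diag} and \eqref{eq:hw}, we can rescale the two blocks of $t$ on
$\bigotimes_jW(p_j)$ so that $\psi^{\otimes m}$ has the eigenvalues $\lambda_k$. By
Lemma~\ref{lem:gauss} for $\bar R$, the irreducible subquotient containing this state is
$M_\nu$. By Lemma~\ref{lem:dw} it contains $\phi^{\otimes m}$, which is therefore
$\tilde v$. From \eqref{eq:diag} we read off
\[
\frac{\mu_1}{\lambda_1}=\prod_jU\frac{b_j-x^-}{b_j-x^+},\qquad
\frac{\mu_2}{\lambda_2}=\prod_jU\frac{a_j-x^-}{a_j-x^+},\qquad
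\frac{\mu_4}{\lambda_4}=\prod_jU\frac{a_j-1/x^+}{a_j-1/x^-}.
\]
Using \eqref{eq:hw} and $(a-x)(a-1/x)=a(a+1/a-x-1/x)$, we obtain in both cases
\begin{equation}\label{eq:mu}
\frac{\mu_1}{\mu_2}=f(x^-),\qquad
\frac{\mu_1}{\mu_4}=\frac{P(u^-)}{P(u^+)}\prod_{j=1}^m\frac{u^--b_j-1/b_j}{u^+-a_j-1/a_j}.
\end{equation}
Comparison with \eqref{eq:even} proves \eqref{eq:PP}. The conditions of
Theorem~\ref{thm:class} are therefore necessary.

\subsection{Construction by fusion}

Now let $(f,P,\tilde P)$ satisfy \eqref{eq:PP}. The series $\lambda_2$ can be adjusted by
a scalar factor in $T(z)$. If $m=0$, then $P=1$ and $T=(\pm1)^B$ is the required
one-dimensional module. Assume that $m\geq1$.

\paragraph{Strings.}
Put $\alpha_j=a_j+1/a_j$ and $\beta_j=b_j+1/b_j$, and order each class in
$\C/\hbar\mathbb Z$ in the direction of $\hbar$. By \eqref{eq:PP}, each class contains
equally many $\alpha$'s and $\beta$'s. Within a class, the order of vanishing of
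$P\tilde P$ at $\theta$ is
\[
\#\{j:\beta_j<\theta\}-\#\{j:\alpha_j\leq\theta\}\ \geq\ 0 .
\]
Taking for $\theta$ the $k$-th smallest $\alpha$ shows that the $k$-th smallest $\beta$
lies below it. After renumbering we thus have
\begin{equation}\label{eq:strings}
\alpha_j-\beta_j=n_j\hbar,\quad n_j\in\mathbb Z_{\geq1},\qquad
(P\tilde P)(u)=\prod_{j=1}^m\prod_{k=1}^{n_j-1}(u-\beta_j-k\hbar).
\end{equation}

\paragraph{Tensor products.}
Let $M$ and $M'$ be irreducible, with data $(f,P,\tilde P)$ and $(f',P',\tilde P')$. In
$M\otimes M'$ the vector $v\otimes v'$ has the eigenvalues $\lambda_k\lambda_k'$, and
$\tilde v\otimes\tilde v'$ has the eigenvalues $\mu_k\mu_k'$. By \eqref{eq:hw},
\eqref{eq:even} and \eqref{eq:mu}, the irreducible subquotients containing these vectors
have the data
\begin{equation}\label{eq:two}
(ff',\,PP',\,\ast)\qquad\text{and}\qquad(ff',\,\ast,\,\tilde P\tilde P').
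\end{equation}
In each case the missing polynomial is fixed by \eqref{eq:PP}.

The module $V(z)$ has $f=U(y-x^-)/(y-x^+)$ and $P=\tilde P=1$. For one string in
\eqref{eq:strings}, choose $x_0=b_j,x_1,\ldots,x_{n_j}=a_j$ with
$x_k+1/x_k=\beta_j+k\hbar$. Tensor successively with the magnons
$(x^+,x^-)=(x_k,x_{k-1})$. In each step the point $x_{k-1}$ cancels from $f$, and
$P\tilde P$ acquires the root $\beta_j+(k-1)\hbar$. The first choice in \eqref{eq:two}
assigns this root to $\tilde P$, and the second assigns it to $P$. Every distribution of
the roots of the string is therefore realised.

Finally, distribute the roots of the given $P$ among the strings, and combine the $m$
modules by the first choice in \eqref{eq:two}. The sign of $f$ is adjusted by the sign of
$U$ for one magnon. The result is a subquotient of a tensor product of fundamental
representations with the given $f$ and $P$. This completes the proof of
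Theorem~\ref{thm:class}. \qed

\medskip

A string of $n$ magnons thus carries $2^{n-1}$ irreducible representations with the same
$f$. The cases $P=1$ and $\tilde P=1$ contain $(\psi^1)^{\otimes n}$ and
$(\phi^1)^{\otimes n}$, respectively. They are the two familiar series of bound states.

\subsection{R-matrices}

Call the set of classes of the $a_j+1/a_j$ in $\C/\hbar\mathbb Z$ the \emph{support}
of $M$.

\begin{corollary}\label{cor:R}
Let $M,M'$ be finite-dimensional irreducible $\Y$-modules of dimension greater than one
with disjoint supports. Then there is an invertible intertwiner
$M\otimes M'\to M'\otimes M$. For three modules with pairwise disjoint supports these
intertwiners satisfy the Yang--Baxter equation.
\end{corollary}

\begin{proof}
Scalar factors in $T$ play no role. Realise $M$ and $M'$ as above inside
$\mathcal V=\bigotimes_iV(z_i)$ and $\mathcal V'=\bigotimes_jV(z_j')$. Then
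$u_i-u_j'\notin\hbar\mathbb Z$. By \eqref{eq:ids} and \eqref{eq:unit}, every
$R(z_i,z_j')$ is finite and invertible.

Their ordered product is $T'_1(z_1)\cdots T'_n(z_n)$, where $T'(z)$ is the rational
function by which $T(z)$ acts on $\mathcal V'$. Its Taylor coefficients at $o$ preserve
every submodule of $\mathcal V'$. Since the curve is irreducible, its values do so as
well. By \eqref{eq:unit}, the inverse of the product has the same form with $\mathcal V$
and $\mathcal V'$ exchanged. The product therefore preserves submodules of either factor,
and it descends to $M\otimes M'$. The intertwining property and the Yang--Baxter equation
descend with it.
\end{proof}

By quasi-triangularity, the product used here is the rational function to which
$\mathcal R$ sums on $\mathcal V\otimes\mathcal V'$. In this sense the universal R-matrix
provides the scattering matrices of all these representations.

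\section{Conclusion}
\label{sec:concl}

We have shown that the R-matrix of AdS/CFT and the Hubbard model descends from a twist of
the $\alg{gl}(2|2)$ Yangian double. The twist is determined by \eqref{eq:Fdef} and
\eqref{eq:J}, and it accounts for the whole deviation from difference form. We have also
classified the finite-dimensional irreducible representations of the AdS/CFT Yangian. Up to
one-dimensional factors, they are exhausted by the fusion of magnons.

\bigskip

The twist is constructed near zero momentum, and its matrix elements may have poles
elsewhere on the curve. For this reason it accommodates any regular dressing factor and
does not single out the physical one. The crossing equation \cite{Janik} relates the
neighbourhoods of two different points of the curve. To derive the phase of \cite{BES},
one would have to compare the twists at these two points.

We have not determined the kernel of the homomorphism in Theorem~\ref{thm:twist}(b), nor
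have we treated indecomposable modules. It would also be useful to express $\mathcal J$ in
terms of currents. We expect it to be related to a rapidity-dependent rotation by the outer
$\alg{sl}(2)$ of the maximal extension, which would connect it with the contraction of
\cite{BHH}.

\end{document}
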